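\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bm}{\mathbf{m}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Coulomb's law for arbitrary holes in a sea of unit rhombi}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider finitely many holes, of any shapes and any charges, placed anywhere in a
sea of unit rhombi. It is shown that as the holes move apart their correlation
is asymptotic to a product of constants, one for each hole, multiplied by the
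Boltzmann weight of the corresponding system of point charges in two dimensional
electrostatics. This proves Ciucu's electrostatic conjecture, both for hexagons
and for tori. The estimate is uniform in the positions of the holes and has a
power-saving error term. The constant attached to a triangular hole of any side
length, even or odd, is evaluated, and it takes the value predicted by Ciucu and
Fischer. The law is also established at every liquid point of a general domain,
where the metric is distorted and a uniform external field appears.
\end{abstract}
\maketitle

\section{Introduction}
The study of gaps in dimer coverings begins with Fisher and
Stephenson~\cite{FS}, who predicted that the correlation of two monomers on the
square lattice decays like the inverse square root of their distance, at the
same rate in every direction. Hartwig~\cite{Har} confirmed the decay along a
diagonal. When the gaps are unions of dimers their correlation is a probability,
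and it is given by the determinantal formulas of Kenyon~\cite{Ken} and of
Kenyon, Okounkov, and Sheffield~\cite{KOS}.

For general gaps on the hexagonal lattice, Ciucu~\cite{CiuPNAS} conjectured that
the correlation obeys Coulomb's law, each gap acting as a point charge. He proved
this for symmetric arrangements of triangles of side two around a single
monomer~\cite{CiuRand}, and for triangles of even side in general position on the
torus~\cite{CiuScale}; see also~\cite{CiuPer} for other periodic graphs.
Gilmore~\cite{Gil} treated collinear triangles of even side and total charge zero
at the centre of a regular hexagon. He also observed that the correlation grows
or decays exponentially when the hexagon is not regular, and in~\cite{Gil2} he
gave a determinant for general holes of even charge.

Holes of odd charge are harder, because removing them destroys the Kasteleyn
orientation. On the square lattice Dub\'edat~\cite{Dub} settled the case of
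monomers in arbitrary positions, and Ciucu~\cite{CiuCol} that of collinear gaps
of any charge. Dub\'edat works on superpositions of an isoradial graph with its
dual, a class that does not contain the hexagonal lattice. On the hexagonal
lattice, Ciucu and Fischer~\cite{CF} analysed three equal triangles of either
parity placed symmetrically about an even one, assuming a conjectural product
formula, and were led to a prediction for the constant attached to each triangle.
The general conjecture appears to have remained open.

Two results are proved here. Theorem~\ref{thm:Main} establishes Ciucu's
conjecture with no restriction on the shapes, charges or positions of the holes,
together with the constants of Ciucu and Fischer. Theorem~\ref{thm:Slope} extends
it to the liquid region of a general domain, and identifies the exponential
factor found in~\cite{Gil} as the effect of a uniform electric field.

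The overall plan is to invert a Kasteleyn matrix with monodromy, and to use the
inverse to follow the correlation as one hole moves by one step. This plan is
Dub\'edat's~\cite{Dub}; single steps of even holes are also studied
in~\cite{CiuStep}. The inverse is controlled here by a weighted estimate, of a
kind familiar from gluing constructions for elliptic equations~\cite{PR}. The
estimate applies to all charges at once and is uniform in the positions. The use
of a Toeplitz determinant for monomers on a line goes back to~\cite{FS,Har}.

\section{Set-up and Results}\label{sec:Setup}
Draw the unit triangular lattice with one family of lines vertical. A \emph{hole}
$h$ is any finite set of unit triangles, connected or not. Its \emph{charge}
$q(h)$ is the number of its right pointing triangles minus the number of its left
pointing ones, and $h$ is \emph{neutral} if $q(h)=0$. Write $M(\cR)$ for the
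number of rhombus tilings of a region $\cR$. The \emph{correlation} of a neutral
hole $\cH$ is
\begin{equation}\label{eq:Corr}
\omega(\cH)=\lim_{N\to\infty}\frac{M(\cR_N\setminus\cH)}{M(\cR_N)},
\end{equation}
where $\cR_N$ is either the regular hexagon of side $N$ centred at the origin, as
in~\cite{Gil}, or the $N\times N$ torus, as in~\cite{CiuPNAS}.
Following~\cite{CiuPNAS} (see also~\cite[Section 3]{CF}), the definition is
extended by induction on $|q(\cH)|$ through
\begin{equation}\label{eq:Charged}
\omega(\cH)=c_0^{-1/2}\lim_{R\to\infty}R^{|q(\cH)|/2}\,\omega(\cH\cup t_R).
\end{equation}
Here $t_R$ is a unit triangle at distance $R$ whose charge has the opposite sign
to $q(\cH)$, and $c_0$ is the limit of $R^{1/2}$ times the correlation of two
opposite unit triangles at distance $R$.

Mark a point in each of the holes $h_1,\dots,h_n$, which are free to move by
lattice translations. Let $d(h_i,h_j)$ be the Euclidean distance between marked
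points, and let $d$ be the least of these distances.

\begin{thm}\label{thm:Main}
All the above limits exist, and hexagons and tori give the same function
$\omega$. For any holes $h_1,\dots,h_n$ and any $\epsilon>0$, as $d\to\infty$,
\[
\omega(h_1\cup\dots\cup h_n)=\Bigl(\prod_{j=1}^n\omega(h_j)+O(d^{-1+\epsilon})\Bigr)
\prod_{1\le i<j\le n}d(h_i,h_j)^{\frac12q(h_i)q(h_j)},
\]
uniformly in the positions of the holes. One has $\omega(h)>0$ if and only if the
complement of $h$ in the plane can be tiled. If $h$ is a triangle of side $k$
then
\[
\omega(h)=\frac{3^{k^2/8}}{(2\pi)^{k/2}}\,G\Bigl(1+\frac k2\Bigr)^2,
\]
where $G$ is the Barnes $G$-function.
\end{thm}

\begin{rmk}
For even $k$ the last expression is the constant $C_h$
of~\cite[Theorem 1]{Gil}, so that theorem is the special case of collinear even
triangles with total charge zero. For odd $k$ it is the value predicted
in~\cite{CF}. In particular two opposite monomers have correlation asymptotic to
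$3^{1/4}G(3/2)^4(2\pi)^{-1}d^{-1/2}$ in every direction. The distances
$d(h_i,h_j)$ need not be comparable with one another.
\end{rmk}

To state the second result, label the right pointing unit triangles by the points
$b\in\mathbb Z^3$ with coordinate sum $0$, and the left pointing ones by the
points $w$ with coordinate sum $-1$, so that the neighbours of $w$ are $w+e_1$,
$w+e_2$ and $w+e_3$. The pair $\{w,w+e_i\}$ is a rhombus of \emph{type} $i$, and
rhombi of type $1$ straddle vertical lines.

Fix positive angles $\theta_1,\theta_2,\theta_3$ with sum $\pi$, and put
$a_i=2\sin\theta_i$. Let $\alpha_1,\alpha_2,\alpha_3\in\mathbb C$ be the
vertices, in anticlockwise order, of a triangle with these angles, circumradius
$1$ and centroid $0$; its sides have lengths $a_i$. Redraw the lattice by the
affine map that puts the centre of the unit triangle $x$ at $\sum_ix_i\alpha_i$,
and write $d_\theta$ for distance in this drawing. For a hole $h$ put
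\[
\bm(h)=\sum_{b\in h}b-\sum_{w\in h}w\in\mathbb Z^3,\qquad
a^{\bm}=a_1^{m_1}a_2^{m_2}a_3^{m_3}.
\]

Let $\mu_\theta$ be the ergodic Gibbs measure on tilings of the plane in which a
given rhombus of type $i$ has probability $\theta_i/\pi$;
see~\eqref{eq:Local}. Say that simply connected tileable regions $\cR_N$
\emph{approximate} $\mu_\theta$ if each bounded set lies in $\cR_N$ for large
$N$, and the probability that a uniform tiling of $\cR_N$ contains any given
finite set of rhombi tends to its probability under $\mu_\theta$. This holds,
with $\theta$ determined by the limit shape, about every point of the liquid
region of a growing hexagon~\cite{Gor}, and more generally of any simply
connected domain with piecewise smooth boundary~\cite{Agg}. At the centre of a
regular hexagon all the $\theta_i$ equal $\pi/3$.

\begin{thm}\label{thm:Slope}
For each $\theta$ there is a translation invariant function $\Omega$ on holes
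with the following properties.
\begin{enumerate}[(i)]
\item If the $\cR_N$ approximate $\mu_\theta$ and $\cH$ is neutral, then the
limit~\eqref{eq:Corr} exists and equals $a^{\bm(\cH)}\Omega(\cH)$.
\item For any holes and any $\epsilon>0$, uniformly as $d\to\infty$,
\[
\Omega(h_1\cup\dots\cup h_n)=\Bigl(\prod_{j}\Omega(h_j)+O(d^{-1+\epsilon})\Bigr)
\prod_{i<j}d_\theta(h_i,h_j)^{\frac12q(h_i)q(h_j)}.
\]
\item $\Omega(h)>0$ if and only if the complement of $h$ can be tiled.
\item $\Omega(h)=(2\pi)^{-k/2}G(1+k/2)^2$ if $h$ is a triangle of side $k$.
\end{enumerate}
\end{thm}

\begin{rmk}
Translating $h$ by $x$ multiplies $a^{\bm(h)}$ by $(a^x)^{q(h)}$. This is the
Boltzmann factor of a uniform external field, which vanishes exactly when
$a_1=a_2=a_3$. For instance, let $a_2=a_3$, and place a right and a left pointing
triangle of side two on a horizontal axis, with their vertical sides on the
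lattice lines numbered $r$ and $l$. The theorem gives the asymptotic value
$(a_1/a_2)^{2(r-l)+4}/(\pi^2(r-l)^2)$. With $a_1/a_2=2/(\xi+1)$ this is the
expression obtained in~\cite[Section 4]{Gil} for hexagons of aspect ratio $\xi$.
\end{rmk}

\begin{rmk}
Moving the marked points in general changes the Coulomb product by a relative
amount of order $1/d$, so the exponent $-1$ cannot be lowered. Whether $\epsilon$
can be removed is not decided here. Free boundaries, which are also considered
in~\cite{Gil}, are not treated.
\end{rmk}

Section~\ref{sec:Exact} expresses the correlation as a finite determinant,
Section~\ref{sec:Inverse} estimates the inverse Kasteleyn matrix in the presence
of triangular holes, and Section~\ref{sec:Asymp} deduces both theorems. From now
on $\theta$ and regions $\cR_N$ approximating $\mu_\theta$ are fixed, and the
lattice is drawn as above. When a unit triangle is used as a complex number, as
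in $|b-w|$, it stands for its centre. Constants may depend on $\theta$, on the
shapes of the holes and on the exponents $\delta,\epsilon$, but never on the
positions of the holes.

\section{An Exact Formula}\label{sec:Exact}
The aim of this section is to write the limit~\eqref{eq:Corr} as a determinant
whose size does not depend on $N$.

Give each rhombus of type $i$ the weight $a_i$, and let $M_a$ denote the weighted
count of tilings. Every tiling of $\cR$ has weight $a^{\bm(\cR)}$, so the
weighted and uniform measures coincide. The Kasteleyn matrix $K$ has entries
$K(w,w+e_i)=a_i$ and zeros elsewhere. It has the two-sided inverse
\[
K^{-1}(b,w)=\int_{|t_1|=|t_2|=|t_3|=1}\frac{t^{b-w}}{a_1t_1+a_2t_2+a_3t_3}\,dt,
\]
where $dt$ is normalised Haar measure. By~\cite{Ken,KOS}, the
$\mu_\theta$-probability of the rhombi $\{w_1,b_1\},\dots,\{w_r,b_r\}$ is
\begin{equation}\label{eq:Local}
\prod_iK(w_i,b_i)\cdot\det\bigl(K^{-1}(b_i,w_j)\bigr)_{1\le i,j\le r},
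\end{equation}
and the same formula holds in $\cR_N$ with the inverse of the restriction $K_N$
of $K$. Let $\lambda$ be the character of $\mathbb Z^3$ with
$\lambda(e_i)=(\alpha_{i+1}-\alpha_{i+2})/a_i$, indices being read modulo $3$.
Then $|\lambda|=1$ and
\begin{equation}\label{eq:Lambda}
\sum_ia_i\lambda(e_i)=\sum_ia_i\lambda(e_i)\alpha_i=0.
\end{equation}
In this notation the asymptotic formula of~\cite[Section 4.4]{KOS} reads
\begin{equation}\label{eq:Kasymp}
K^{-1}(b,w)=S_0(b,w)+O(|b-w|^{-2}),\qquad
S_0(b,w)=\frac1\pi\Im\frac{\lambda(b)\bar\lambda(w)}{b-w}.
\end{equation}

Now let $\cH$ be a hole, and regard the triangles outside it as the vertices of a
subgraph of the hexagonal lattice. Call signs $\sigma(w,b)=\pm1$ on its edges
\emph{admissible} if their product along each cycle is $-1$ raised to the number
of enclosed triangles of $\cH$. Let $D$ be the matrix with entries
$\sigma(w,b)K(w,b)$, where $w,b\notin\cH$. Two admissible choices give matrices
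that differ only by signs of rows and columns.

If $\cH$ is neutral, join its triangles in pairs by curves, with union $\gamma$,
and change the sign of an edge each time that $\gamma$ crosses it. This gives
admissible signs with finitely many entries $-1$. For any such signs, let $K+V$
be the direct sum of $D$ and a permutation matrix indexed by the triangles of
$\cH$. Then $V$ has finitely many non-zero entries.

\begin{thm}\label{thm:Exact}
For neutral $\cH$ put $\Omega(\cH)=|\det(\Id+K^{-1}V)|$. Then
\[
\frac{M_a(\cR_N\setminus\cH)}{M_a(\cR_N)}\to\Omega(\cH),\qquad
\frac{M(\cR_N\setminus\cH)}{M(\cR_N)}\to a^{\bm(\cH)}\Omega(\cH).
\]
If all $\theta_i=\pi/3$, the same holds for the $N\times N$ tori.
\end{thm}

The proof uses the following proposition, which is needed again in
Section~\ref{sec:Asymp}. Let $|v|_\circ$ be the number of steps from a fixed
lattice point to the lattice point $v$, and let $B_r$ be the hexagon with
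boundary $|v|_\circ=r$.

\begin{prop}\label{prop:Flex}
Let $h$ and $h'$ have equal charges, and suppose that the complement of $h'$ can
be tiled. Let $t$ be a random tiling of the complement of $h$. Suppose that every
sufficiently distant rhombus has probability at least $c>0$, and that two rhombi
crossing $\partial B_r$ at distance $s$ from each other have covariance
$O((1+s)^{-2})$, uniformly in $r$. Then for large $r$, with positive probability,
$t$ can be turned into a tiling of the complement of $h'$ by changing only rhombi
contained in $B_{2r}$.
\end{prop}

\begin{proof}
Identify each rhombus with the lattice edge $e$ that it straddles, oriented with
the right pointing triangle on its left, and let $p(e)$ be its probability. Fix a
tiling $t'$ of the complement of $h'$, and fix a large $r_0$. The sum of
$\one_t-p$ around any triangle outside $B_{r_0}$ is zero, and so is its signed
sum along $\partial B_{r_0}$. The same holds for $\one_{t'}-p$, because
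$q(h)=q(h')$. Hence there are functions $H_t,H_{t'}$ on $\{|v|_\circ\ge r_0\}$
with increments $\nabla H_t=\one_t-p$ and $\nabla H_{t'}=\one_{t'}-p$.

Normalise $H_t$ to vanish at one point of $\partial B_{2r}$. At any other point
of $\partial B_{2r}$ it has mean zero and variance $O(r)$, and
$|\nabla H_t|\le1$. Chebyshev's inequality at boundedly many equally spaced
points shows that $|H_t|\le cr$ on $\partial B_{2r}$ with probability tending to
one. Assume this event.

The condition $p+\nabla H\ge0$ is preserved by pointwise maxima and minima. It
holds for $H_t$, for $H_{t'}$, and for $\pm U$, where
$U(v)=c\,\bigl||v|_\circ-r\bigr|$. Define $H$ to be the median of $-U,H_{t'},U$
for $r_0\le|v|_\circ\le r$, and the median of $-U,H_t,U$ for
$r\le|v|_\circ\le2r$. For large $r$ one has $H=H_{t'}$ on $\partial B_{r_0}$ and
$H=H_t$ on $\partial B_{2r}$. So the weights $\one_{t'}$ in $B_{r_0}$,
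$p+\nabla H$ in the annulus, and $\one_t$ outside $B_{2r}$ fit together. They are
non-negative, and their sum is one at each triangle not in $h'$. The perfect
matching polytope of a finite bipartite graph has integer vertices, so the
weights inside $B_{2r}$ may be replaced by zeros and ones.
\end{proof}

\begin{prop}\label{prop:Conv}
For all $b$ and $w$ one has $K_N^{-1}(b,w)\to K^{-1}(b,w)$.
\end{prop}

\begin{proof}
Any finite set of rhombi that belongs to some tiling of the plane has positive
$\mu_\theta$-probability. To see this, apply Proposition~\ref{prop:Flex} with
$h=\emptyset$ and $h'$ the union of these rhombi, using~\eqref{eq:Local}
and~\eqref{eq:Kasymp}. Retiling a bounded set does not alter the probability of a
pattern in $\cR_N$, and therefore does not alter it in the limit.

Now induct on the graph distance from $b$ to $w$. Take a shortest path
$b=b_0,w_1,b_1,\dots,w_k,b_k,w_{k+1}=w$. By~\eqref{eq:Local} for the rhombi
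$\{b_i,w_{i+1}\}$, the determinant of
$(K_N^{-1}(b_i,w_j))_{0\le i\le k,\,1\le j\le k+1}$ converges to the
corresponding determinant for $K^{-1}$. By induction, so does every entry other
than $K_N^{-1}(b,w)$. It is therefore enough to show that the cofactor of this
entry has a non-zero limit, that is, that the rhombi $\{w_i,b_i\}$,
$1\le i\le k$, have positive probability.

A shortest path never uses both of the steps $e_i$ and $-e_i$. So either these
rhombi all have one type, or the steps $b_i\to w_{i+1}$ all have one type. In the
second case the rhombi lie in distinct parallel strips of the lattice, and each
strip can be tiled by translates of its rhombus. In both cases they belong to a
tiling of the plane.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Exact}]
The first step is Kasteleyn's argument~\cite{Kas}. By Euler's formula, a cycle of
length $2k$ enclosing $r$ vertices has $k+r$ odd. If it arises from superposing
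two tilings of $\cR_N\setminus\cH$, then it encloses an even number of triangles
not in $\cH$, so the product of $\sigma$ along it is $(-1)^{k-1}$. All tilings
thus contribute to $\det(K_N+V)$ with the same sign. The weighted ratio is
therefore $|\det(\Id+K_N^{-1}V)|$, and Proposition~\ref{prop:Conv} applies. The
unweighted ratio is $a^{\bm(\cH)}$ times the weighted one.

For the torus $\mathbb T_N$, a common edge weight may be scaled to $1$. Place
$\cH$ and $\gamma$ away from the two seams. For $\varepsilon\in\{\pm1\}^2$, let
$K^\varepsilon$ be the Kasteleyn matrix in which the $N$ edges crossing the
$i$-th seam are multiplied by $\varepsilon_i$. The signs of tilings are governed
by a quadratic form, as in~\cite{CR}. Given a tiling $t$ of
$\mathbb T_N\setminus\cH$, the sum of $t$, $\gamma$ and all the edges of the
graph is a cycle modulo $2$. Let $x(t)\in(\mathbb Z/2)^2$ be its homology class,
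and let $Q(x)$ be $0$ for $x=0$ and $1$ otherwise, so that
$Q(x+y)\equiv Q(x)+Q(y)+x\cdot y$ for the intersection pairing.

Suppose that $t$ is rotated along a cycle of length $2k$ and class $y$, which
meets $\gamma$ in $g$ points. Its sign in $\det(K^{(1,1)}+V)$ is multiplied by
$(-1)^{k-1+g}$. For a contractible cycle this equals $1$, as before. A
non-contractible cycle has $y\ne0$ and total turning zero, so exactly $k$ edges
leave it to the left, none of them in $t$. Pushing it slightly to the left shows
that $x(t)\cdot y\equiv k+g$. In either case the factor is
$(-1)^{Q(x(t)+y)-Q(x(t))}$, so the sign of $t$ is a constant times
$(-1)^{Q(x(t))}$. The intersection number of $x(t)$ with a seam is $N$ plus the
number of edges of $t$ crossing that seam. Fourier expansion on
$(\mathbb Z/2)^2$ now gives
\begin{equation}\label{eq:Torus}
M(\mathbb T_N\setminus\cH)=\Bigl|\sum_\varepsilon
c_\varepsilon\det(K^\varepsilon+V)\Bigr|,
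\end{equation}
with coefficients $c_\varepsilon=\pm\frac12$ that do not depend on $\cH$.

It remains to show that
\begin{equation}\label{eq:Torus2}
\det(K^\varepsilon+V)=\det(\Id+K^{-1}V)\det K^\varepsilon+o(M(\mathbb T_N)).
\end{equation}
Clearly $|\det K^\varepsilon|\le M(\mathbb T_N)$. Identifying $w$ with $w+e_3$,
the eigenvalues of $K^\varepsilon$ are $1+t_1+t_2$, where $t_i^N=\varepsilon_i$.
The function $1+t_1+t_2$ has two simple zeros on the unit torus, with
$t_1=e^{\pm2\pi i/3}$. They lie at distance at least $c/N$ from the grid, unless
$3\mid N$ and $\varepsilon=(1,1)$. Outside this case the entries of
$(K^\varepsilon)^{-1}$ are Riemann sums converging to those of $K^{-1}$,
and~\eqref{eq:Torus2} follows.

In the remaining case $\det K^\varepsilon=0$. Let $\Delta$ be the product of the
non-zero eigenvalues. For fixed $t_1$, the product of the eigenvalues over
$t_2^N=\pm1$ has modulus $|Y\mp1|$, where $Y=(-1-t_1)^N$. If $t_1$ is $j\ge1$
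grid steps from the nearer of $e^{\pm2\pi i/3}$, then
$\bigl|\log|Y|\bigr|\ge cj$, so the product of the ratios $|Y-1|/|Y+1|$ over
these $t_1$ is bounded. For $t_1=e^{\pm2\pi i/3}$ one has $Y=1$, and the non-zero
eigenvalues have product of modulus $N$. Hence
$\Delta=O(N^2|\det K^{(1,-1)}|)=O(N^2M(\mathbb T_N))$. The projection $\Pi$ onto
the kernel of $K^\varepsilon$ has entries $O(N^{-2})$, so
$(K^\varepsilon+\tau\Pi)^{-1}$ has bounded entries when $|\tau|=N^{-2}$. On this
circle $\det(K^\varepsilon+\tau\Pi+V)=O(N^{-4}|\Delta|)$, and by the maximum
principle the same bound holds at $\tau=0$. This proves~\eqref{eq:Torus2}, and
the theorem follows from~\eqref{eq:Torus}.
\end{proof}

The formula shows that $\Omega$ is invariant under translations, and under the
half-turns of the lattice that exchange left and right pointing triangles.

\begin{cor}\label{cor:Green}
Let $\cH$ be neutral. If $\Omega(\cH)=0$, there is a non-zero function
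$f(b)=O(1/|b|)$ with $Df=0$. Otherwise $D$ has a right inverse $\cG$ whose
columns are $O(1/|b|)$, and $\cG$ is the entrywise limit of the inverses of $D$
in $\cR_N\setminus\cH$. If moreover $\sigma$ remains admissible for a neutral
hole $\cH'\supset\cH$, then
\begin{equation}\label{eq:Jacobi}
\Omega(\cH')=\Omega(\cH)\,\bigl|\det\cG|_{\cH'\setminus\cH}\bigr|.
\end{equation}
\end{cor}

\begin{proof}
If $\Omega(\cH)=0$, take a non-zero solution of $f=-K^{-1}Vf$. It satisfies
$(K+V)f=0$, and so it vanishes on $\cH$. Otherwise restrict
$(\Id+K^{-1}V)^{-1}K^{-1}$ to the triangles outside $\cH$.
Equation~\eqref{eq:Jacobi} is the limit of Jacobi's complementary minor identity
in $\cR_N\setminus\cH$.
\end{proof}

\section{The Inverse Matrix}\label{sec:Inverse}
The purpose of this section is to describe $\cG$ near the holes when all of them
are triangles. For $k\ge0$ let
\[
T_k=\{x:x_1\ge0,\ x_2\ge0,\ x_3\ge1-k\},\qquad
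T_{-k}=\{x:x_1\le-1,\ x_2\le k-1,\ x_3\le0\}.
\]
These are triangles of side $k$ and charge $\pm k$. Their vertical sides are
lined by the unit triangles $b_x=(0,x,-x)$ and $w_x=(-1,x,-x)$ respectively,
where $0\le x<k$. A \emph{system} $\cT$ is a union of translates of
$T_{q_1},\dots,T_{q_n}$, with centres $z_1,\dots,z_n$. (If $q_j=0$ the triangle is
empty, and $z_j$ is a lattice point.) Put
\[
d=\min_{i\ne j}|z_i-z_j|,\qquad\rho(z)=1+\min_j|z-z_j|,\qquad
\Phi(z)=\prod_j(z-z_j)^{q_j/2},
\]
where $d$ is assumed to be large, and $d=\infty$ if $n=1$.

Choose a branch of $\Phi$ at each unit triangle outside $\cT$. Let $\sigma(w,b)$
be $1$ or $-1$ according as continuation along the edge does or does not carry
one branch to the other. These signs are admissible. A change of branches only
changes signs of rows and columns of $D$, so in any disc that misses $\cT$ one
may take $\Phi$ holomorphic and $\sigma=1$. Multiplying $\Phi$ by a non-zero
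constant is also harmless.

For $0<\delta<1$, and for functions $f(b)$ and $u(w)$ defined outside $\cT$, put
\[
\|f\|_\delta=\sup_b\frac{\rho(b)^\delta|f(b)|}{|\Phi(b)|},\qquad
\|u\|'_\delta=\sup_w\frac{\rho(w)^{1+\delta}|u(w)|}{|\Phi(w)|}.
\]

\begin{thm}\label{thm:Est}
There are constants $d_0$ and $C$ such that, for every system with $d\ge d_0$,
every $f$ with $\|f\|_\delta<\infty$ satisfies
$\|f\|_\delta\le C\|Df\|'_\delta$.
\end{thm}

The theorem rests on two propositions. The first controls $f$ away from the
holes, and the second controls it near them.

If $F$ is holomorphic and bounded by $B$ in a disc of large radius $r$ about $w$,
then Taylor's formula and~\eqref{eq:Lambda} give
$K(\lambda F)(w)=O(Br^{-2})$. The same holds for $((\bar\lambda F)K)(b)$. When
$\rho(z)$ is large, $|\Phi|$ varies by a bounded factor within distance
$3\rho(z)/4$ of $z$. Therefore
\begin{equation}\label{eq:Taylor}
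D(\lambda\Phi F)(w)=O\Bigl(\frac{B|\Phi(w)|}{\rho(w)^2}\Bigr),\qquad
\bigl((\bar\lambda F/\Phi)D\bigr)(b)=O\Bigl(\frac{B}{|\Phi(b)|\rho(b)^2}\Bigr),
\end{equation}
whenever $F$ is holomorphic and bounded by $B$ within distance $\rho/12$ of the
point concerned. When $\rho$ is bounded, it suffices that $|F|\le B$ at the
neighbouring triangles.

Let $\eta$ be the continuous function that equals $1$ on $[0,\frac14]$, equals
$0$ on $[\frac12,\infty)$, and is linear in between. Fix a large $r_0$. Put
$P(b,w)=0$ if $\rho(b)<r_0$, and otherwise put
\[
P(b,w)=S(b,w)+\eta\Bigl(\frac{|b-w|}{\rho(b)}\Bigr)\bigl(K^{-1}(b,w)-S_0(b,w)\bigr),
\]
where
\[
S(b,w)=\frac1\pi\Im\frac{\lambda(b)\bar\lambda(w)\Phi(b)}{\Phi(w)(b-w)}
\]
and the branches are chosen to be holomorphic near $b$. Let $E=PD-\Id$.

\begin{prop}\label{prop:Par}
One has
\begin{equation}\label{eq:PE}
|P(b,w)|\le\frac{C|\Phi(b)|}{|\Phi(w)|\,|b-w|},\qquad
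|E(b,b')|\le\frac{C|\Phi(b)|}{|\Phi(b')|\,\rho(b')^2\,(\rho(b)+|b-b'|)}.
\end{equation}
If $\|f\|_\delta$ and $\|Df\|'_\delta$ are finite, then $f=P(Df)-Ef$ and
\begin{equation}\label{eq:Star}
|f(b)|\le C|\Phi(b)|\bigl(\rho(b)^{-\delta}\|Df\|'_\delta+\rho(b)^{-1}\|f\|_\delta\bigr).
\end{equation}
\end{prop}

\begin{proof}
The bound for $P$ follows from~\eqref{eq:Kasymp}. The bound for $E$ is trivial
if $\rho(b)<r_0$, so assume that $\rho(b)\ge r_0$.

If $|b-b'|\le\rho(b)/5$, then $P=K^{-1}+(S-S_0)$ at the neighbours of $b'$. The
function $w\mapsto(\Phi(b)/\Phi(w)-1)/(b-w)$ is holomorphic and $O(1/\rho(b))$ in
the disc of radius $3\rho(b)/4$ about $b$. Hence $E(b,b')=O(\rho(b)^{-3})$, as
required.

If $|b-b'|>\rho(b)/5$, then $\rho(b')\le6|b-b'|$, and~\eqref{eq:Taylor} with
$F(w)=1/(b-w)$ gives the required bound for $SD$. The second term of $P$
contributes only when $|b-b'|\le\rho(b)/2+O(1)$. There
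$K^{-1}-S_0=O(\rho(b)^{-2})$ and $(K^{-1}-S_0)K=O(\rho(b)^{-3})$, while the
cut-off has increments $O(1/\rho(b))$. So this contribution is $O(\rho(b)^{-3})$,
and~\eqref{eq:PE} is proved.

To obtain $f=P(Df)-Ef$, sum $P(b,w)D(w,b')f(b')$ over a disc of radius $R$ in the
two possible orders. The boundary terms are $O(R\cdot R^{-1}\cdot R^{-\delta})$,
and they vanish as $R\to\infty$. Finally, bounding each negative power of
$\rho(z)$ by the sum over $j$ of the same power of $1+|z-z_j|$ gives
\[
\sum_w\frac{\rho(w)^{-1-\delta}}{|b-w|}=O(\rho(b)^{-\delta}),\qquad
\sum_{b'}\rho(b')^{-2-\delta}=O(1).
\]
Together with~\eqref{eq:PE} this yields~\eqref{eq:Star}.
\end{proof}

\begin{prop}\label{prop:Liou}
For the system consisting of a single triangle $T_q$, if $Df=0$ and
$\|f\|_\delta<\infty$ then $f=0$.
\end{prop}

\begin{proof}
By~\eqref{eq:Star}, $f=O(\rho^{q/2-1})$. Put $k=|q|$, and take $\sigma=(-1)^k$ on
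the edges $\{w_x,b_x\}$ with $x<0$ and $\sigma=1$ elsewhere. Write
$f_t(x)=f(t,x,-t-x)$. Extend $f$ to the triangles of $T_q$ so that
\begin{equation}\label{eq:Rec}
a_1f_{t+1}(x)+a_2f_t(x+1)+a_3f_t(x)=0\qquad\text{for all }x\text{ and all }t\ne-1.
\end{equation}
For $q\ge0$ the extension by zero does this. For $q<0$, use~\eqref{eq:Rec} itself
to define the missing values, in order of increasing $t$. Put
\[
u(x)=f_0(x),\qquad v(x)=-\bigl(a_2f_{-1}(x+1)+a_3f_{-1}(x)\bigr)/a_1.
\]
The equations at the triangles $w_x$ say that
\begin{equation}\label{eq:uv}
v(x)=u(x)\quad(x\ge k),\qquad v(x)=(-1)^ku(x)\quad(x<0),
\end{equation}
and that, if $q\ge0$, also $u(x)=v(x)=0$ for $0\le x<k$.

Regard $\hat f_t(s)=\sum_xf_t(x)s^x$ as a distribution on the unit circle, and
put $g(s)=-(a_3+a_2/s)/a_1$. Then $\hat f_{t+1}=g\hat f_t$ for $t\ne-1$, and
$\hat v=g\hat f_{-1}$. One has $|g|<1$ on the open arc
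\begin{equation}\label{eq:Arc}
I=\{-e^{i\phi}:|\phi|<\theta_1\},
\end{equation}
whose end points will be called $\zeta$ and $\bar\zeta$, and $|g|>1$ on the
complementary open arc $J$. If $\chi$ is a test function supported in $J$, then
$\langle\hat u,\chi\rangle=\langle\hat f_t,g^{-t}\chi\rangle$. This tends to zero
as $t\to\infty$, because $f$ grows at most polynomially. So $\hat u=0$ on $J$. In
the same way $\hat f_t=0$ on $I$ for all $t<0$, and hence $\hat v=0$ on $I$.
Since $g$ has no zeros outside $I$, it is enough to prove that $u=v=0$.

Suppose first that $q=k\ge0$. Define
\[
U(s)=\sum_{x\ge k}u(x)s^x\quad(|s|<1),\qquad U(s)=-\sum_{x<0}u(x)s^x\quad(|s|>1).
\]
The two boundary values of $U$ agree on $J$, and they differ by the factor
$(-1)^k$ on $I$. Put $W=U\cdot((s-\zeta)(s-\bar\zeta))^{k/2}$, with the cut along
$I$. Holomorphic functions of polynomial growth with equal distributional
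boundary values continue one another~\cite[Section 3.1]{Hor}, so $W$ is
holomorphic on $\mathbb C\setminus\{\zeta,\bar\zeta\}$. Near the circle,
$|U(s)|\le C\bigl|1-|s|\bigr|^{-(k+1)/2}$. Take $0<p<2/(k+1)$, and average the
subharmonic function $|U|^p$ over the disc of radius $|s-\zeta|/2$ about $s$.
This gives $U=O(|s-\zeta|^{-(k+1)/2})$ near $\zeta$, and similarly near
$\bar\zeta$. Both singularities of $W$ are therefore removable. But $W=O(s^k)$ at
the origin and $W=O(s^{k-1})$ at infinity, so $W=0$.

Suppose now that $q=-k<0$. Then $u$ and $v$ are $O(|x|^{-k/2-1})$, so $\hat u$
and $\hat v$ lie in the H\"older class $C^{k/2-1/4}$. Each vanishes on one side
of $\zeta$, so each is $O(|s-\zeta|^{k/2-1/4})$, and likewise at $\bar\zeta$. The
function $(\hat u-\hat v)^2$ is a polynomial of degree at most $2k-2$. For even
$k$ this is immediate from~\eqref{eq:uv}. For odd $k$, $\hat u-\hat v$ contains
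only powers $s^x$ with $x<k$, while $\hat u+\hat v$ contains only powers with
$x\ge0$, and their squares are equal because $\hat u\hat v=0$. This polynomial
vanishes to order at least $k$ at both $\zeta$ and $\bar\zeta$, so it is zero.
Thus $\hat u=\hat v$, and this function vanishes on both $I$ and $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Est}]
If the theorem fails, there is a sequence of systems with $d\to\infty$ (or with
$n=1$), and of functions with $\|f\|_\delta=1$ and $\|Df\|'_\delta\to0$.
By~\eqref{eq:Star}, $\rho^\delta|f|/|\Phi|$ exceeds $\frac12$ at some triangle
within bounded distance of a centre $z_j$. Pass to a subsequence along which $j$
is fixed, and translate the $j$-th hole to $T_{q_j}$. Divide both $\Phi$ and $f$
by a constant, complex for $\Phi$ and its modulus for $f$, so that
$\Phi/(z-z_j)^{q_j/2}$ equals $1$ at $z_j$. This quotient then tends to $1$
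locally uniformly. A diagonal subsequence of the functions $f$ converges
pointwise to a non-zero solution of $Df=0$ for the single triangle $T_{q_j}$, of
finite norm. This contradicts Proposition~\ref{prop:Liou}.
\end{proof}

For a neutral system, $|\Phi|\to1$ at infinity, so every function that is
$O(1/|b|)$ has finite norm. Corollary~\ref{cor:Green} and Theorem~\ref{thm:Est}
therefore show that $\Omega(\cT)>0$, and that $\cG$ exists, whenever $d\ge d_0$.

\begin{prop}\label{prop:Single}
Consider the single triangle $T_q$, with its centre taken as the origin of
$\mathbb C$, so that $\Phi=z^{q/2}$. There are a real matrix $\cG_q$ with
$D\cG_q=\Id$, and complex functions $\phi_q(b)$ and $\psi_q(w)$ with $D\phi_q=0$,
such that for every $\delta\in(0,1)$ and every fixed $w$,
\begin{align}
\phi_q(b)&=\lambda(b)b^{q/2}+O(|b|^{q/2-\delta}),\label{eq:phi}\\
\cG_q(b,w)&=\Im\bigl(\psi_q(w)\lambda(b)b^{q/2-1}\bigr)+O(|b|^{q/2-1-\delta}).\label{eq:psi}
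\end{align}
Moreover, if $|b|$ and $|w|$ are large and comparable, then up to sign
\begin{equation}\label{eq:Far}
\cG_q(b,w)=\eta(|b-w|/|w|)K^{-1}(b,w)+O(1/|w|).
\end{equation}
\end{prop}

\begin{proof}
If $\|u\|'_\delta<\infty$, then $Df=u$ has a unique solution of finite norm. For
finitely supported $u$, add a distant translate of $T_{-q}$, solve by means of
$\cG$, and let that triangle recede; Theorem~\ref{thm:Est} provides a pointwise
limit along a subsequence. For general $u$, truncate and pass to the limit in the
same way. By uniqueness, the solution does not depend on $\delta$.

Let $\cG_q(\cdot,w)$ be the solution for $u=\one_w$. By~\eqref{eq:Taylor},
$\|D(\lambda\Phi)\|'_\delta<\infty$, and subtracting the corresponding solution
from $\lambda\Phi$ gives $\phi_q$. Applying $D$ to the first term on the right
of~\eqref{eq:Far} gives $\one_w$ and an error $O(|w|^{-2})$, supported within
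distance $|w|/2+O(1)$ of $w$. So~\eqref{eq:Far} follows from
Theorem~\ref{thm:Est}.

For~\eqref{eq:psi}, put $f=\cG_q(\cdot,w)$, and use
$f(b)=P(b,w)-\sum_{b'}E(b,b')f(b')$ with $|b|$ large. By~\eqref{eq:PE}, the terms
with $|b'|>|b|/4$ contribute $O(|b|^{q/2-1-\delta})$. For the other terms $P=S$
at the neighbours $w'$ of $b'$. Writing
$\frac1{b-w'}=\frac1b+\frac{w'}{b(b-w')}$ and using~\eqref{eq:Taylor} gives
\[
E(b,b')=\frac1\pi\Im\bigl(\lambda(b)b^{q/2-1}X(b')\bigr)
+O\Bigl(\frac{|b|^{q/2-2}}{|\Phi(b')|\rho(b')}\Bigr),
\]
where $X=(\bar\lambda/\Phi)D=O(|\Phi|^{-1}\rho^{-2})$. Since
$f=O(|\Phi|\rho^{-\delta})$, these errors also sum to $O(|b|^{q/2-1-\delta})$,
and $\sum_{|b'|>|b|/4}|X(b')f(b')|=O(|b|^{-\delta})$. Thus~\eqref{eq:psi} holds
with $\pi\psi_q(w)=\bar\lambda(w)/\Phi(w)-\sum_{b'}X(b')f(b')$.
\end{proof}

The next theorem says that, to first order, each hole feels the others only
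through the complex electric field
\[
A_j=\sum_{i\ne j}\frac{q_i}{2(z_j-z_i)}.
\]

\begin{thm}\label{thm:Expand}
Let $\cT$ be neutral, and translate it so that its $j$-th hole is $T_q$, where
$q=q_j$. Let $w$ lie within bounded distance of $z_j$. If $b$ does too, then, for
a suitable choice of branches,
\[
\cG(b,w)=\cG_q(b,w)+\Im\bigl(A_j\phi_q(b)\psi_q(w)\bigr)+O(d^{-2+\epsilon}).
\]
If $b$ lies within bounded distance of another centre, then
$\cG(b,w)=O(d^{-1}|\Phi(b)/\Phi(w)|)$.
\end{thm}

\begin{proof}
Take $z_j=0$, write $\psi=\psi_q(w)$, and let $\delta=1-\epsilon/2>\frac12$.
Normalise $\Phi$ so that
\[
\Phi(z)/z=z^{q/2-1}\bigl(1+A_jz+O(|z|^2/d^2)\bigr)\qquad(|z|\le3d/4).
\]
For $i\ne j$ there are constants $c_i$ such that
\[
\Phi(z)/z=c_i(z-z_i)^{q_i/2}\bigl(1+O(|z-z_i|/d)\bigr)\qquad(|z-z_i|\le3d/4),
\]
and $c_i(z-z_i)^{q_i/2}=O(|\Phi(z)|/d)$ in that disc. Let $\phi^{(i)}$ be the
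translate of $\phi_{q_i}$ to the $i$-th hole, scaled so that it is asymptotic to
$\lambda(b)(b-z_i)^{q_i/2}$. The idea is to replace the displayed terms of
$\Phi(z)/z$ by exact solutions. Put
\begin{align*}
r_j(b)&=\cG_q(b,w)-\Im\bigl(\psi\lambda(b)b^{q/2-1}\bigr)
+\Im\bigl(A_j\psi\,(\phi_q(b)-\lambda(b)b^{q/2})\bigr),\\
r_i(b)&=\Im\bigl(c_i\psi\,(\phi^{(i)}(b)-\lambda(b)(b-z_i)^{q_i/2})\bigr)\qquad(i\ne j),\\
f(b)&=\Im\bigl(\psi\lambda(b)\Phi(b)/b\bigr)+\sum_{i=1}^n\eta(|b-z_i|/d)\,r_i(b).
\end{align*}

Within distance $d/4$ of any centre, $f$ differs from an exact solution of
$Df=\one_w$ by $\Im(\psi\lambda\Phi F)$, where $F$ is holomorphic and
$O(\rho/d^2)$. So~\eqref{eq:Taylor} gives
\[
Df-\one_w=O(|\Phi|\rho^{-1}d^{-2})\qquad(\rho\le d/5).
\]
Where $\rho>d/5$, the first term of $f$ contributes $O(|\Phi|\rho^{-3})$. On the
part of this set that meets the support of its cut-off, each $r_i$ is
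$O(|\Phi|d^{-1-\delta})$ by~\eqref{eq:phi} and~\eqref{eq:psi}, and
$Dr_i=O(|\Phi|d^{-3})$ by~\eqref{eq:Taylor}. These terms therefore contribute
$O(|\Phi|d^{-2-\delta})$, and only where $\rho\le d$. Altogether
$\|Df-\one_w\|'_{1-\delta}=O(d^{-2\delta})$, and Theorem~\ref{thm:Est} gives
\[
\|\cG(\cdot,w)-f\|_{1-\delta}=O(d^{-2+\epsilon}).
\]
Near $z_j$ one has $f=\cG_q(\cdot,w)+\Im(A_j\psi\phi_q)+O(d^{-2})$, and near any
other centre $f=O(|\Phi|/d)$. Since $|\Phi(w)|$ is of order one, the theorem
follows.
\end{proof}

\section{Asymptotics}\label{sec:Asymp}
This last section derives Theorems~\ref{thm:Main} and~\ref{thm:Slope}. General
holes are first compared with triangles, then the dependence on position is
found, and finally the constants are evaluated.

To each hole $h$ attach a translate $T$ of $T_{q(h)}$, which moves with it.

\begin{prop}\label{prop:Shape}
There are numbers $\kappa(h)\ge0$ such that, for holes $h_1,\dots,h_n$ of total
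charge zero with attached system $\cT$,
\[
\Omega(h_1\cup\dots\cup h_n)=\Omega(\cT)\Bigl(\prod_j\kappa(h_j)+O(1/d)\Bigr).
\]
One has $\kappa(h)>0$ if and only if the complement of $h$ can be tiled.
\end{prop}

\begin{proof}
Let $h$ have charge $q$, and take a lattice hexagon $B$ containing $h$ and $T$ in
its interior. Let $Z$ range over the holes of charge $q$ that consist of $B$ and
some of the unit triangles sharing an edge with it. Let $N_h(Z)$ be the weighted
number of tilings of $Z\setminus h$ in which every rhombus contains a triangle of
$B$. Put
\[
\kappa(h)=\sum_ZN_h(Z)\,\bigl|\det\cG_q|_{Z\setminus T}\bigr|.
\]
Sort the tilings of $\cR_N\setminus\bigcup h_j$ according to the sets $Z_j$. Each
$Z_j$ is connected and has the same charge as its triangle, so the signs for
$\cT$ remain admissible for $\bigcup Z_j$. By~\eqref{eq:Jacobi},
\[
\frac{\Omega(\bigcup h_j)}{\Omega(\cT)}
=\sum_{Z_1,\dots,Z_n}\prod_jN_{h_j}(Z_j)\cdot
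\bigl|\det\cG|_{\bigcup Z_j\setminus\cT}\bigr|.
\]
The matrix on the right has square diagonal blocks, one for each hole. Divide the
rows of block $j$, and multiply its columns, by
$\prod_{i\ne j}|z_j-z_i|^{q_i/2}$. This leaves the determinant unchanged. By
Theorem~\ref{thm:Expand}, the off-diagonal blocks are now $O(1/d)$, and the
diagonal blocks differ from those of $\cG_{q_j}$ by $O(1/d)$. This proves the
formula. Applied to $h$ and a distant translate of $T_{-q}$, it also shows that
$\kappa(h)$ does not depend on $B$.

If the complement of $h$ cannot be tiled, then by compactness $N_h=0$ for large
$B$, so $\kappa(h)=0$. Suppose that it can be tiled. Take a uniform tiling of
$\cR_N$ with $T$ and a translate of $T_{-q}$ removed, let $N\to\infty$, and then
let the second triangle recede. By Corollary~\ref{cor:Green} and
Theorem~\ref{thm:Expand}, the limit is a random tiling of the complement of $T$,
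with probabilities given by~\eqref{eq:Local} with $D,\cG_q$ in place of
$K,K^{-1}$. By~\eqref{eq:Far} and~\eqref{eq:Kasymp}, it satisfies the hypotheses
of Proposition~\ref{prop:Flex}. So for $B=B_{2r}$ with $r$ large, some $Z$ with
$N_h(Z)>0$ occurs with positive probability. That probability equals
$N_T(Z)\bigl|\det\cG_q|_{Z\setminus T}\bigr|$, whence $\kappa(h)>0$.
\end{proof}

The smallest case will serve for calibration. Two consecutive triangles
$b_x,b_{x+1}$ force one rhombus of type $1$, with which they make up a translate
of $T_2$, and similarly for $T_{-2}$. No signs are needed for these holes.
By~\eqref{eq:Jacobi} with $\cH=\emptyset$ and by~\eqref{eq:Kasymp}, the
correlation of two such pairs at displacement $z$ is the modulus of a $2\times2$
determinant with entries $\pi^{-1}\Im(X\zeta^{i-j})+O(|z|^{-2})$. Here
$|X|=1/|z|$ and $\zeta=\lambda(e_2-e_3)=-e^{i\theta_1}$. The determinant is
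asymptotic to $\sin^2\theta_1/(\pi^2|z|^2)$. Dividing by the weight $a_1^2$ of
the forced rhombi gives, for charges $2$ and $-2$,
\begin{equation}\label{eq:Two}
\Omega(\cT)\sim\frac1{4\pi^2|z_1-z_2|^2}.
\end{equation}

\begin{prop}\label{prop:Step}
Let $\cT$ be neutral, and let $\cT'$ be obtained by translating its $j$-th hole
by a lattice edge $v\in\mathbb C$. Then
\[
\log\Omega(\cT')-\log\Omega(\cT)=\Re(q_jvA_j)+O(d^{-2+\epsilon}).
\]
\end{prop}

\begin{proof}
There is nothing to prove if $q_j=0$. Otherwise let $T$ be the $j$-th hole, and
let $Z$ be the convex hull of $T\cup(T+v)$. This is a trapezium of charge $q_j$,
formed from $T$ and one row of parallel rhombi. Extending the sides of $T$ to
rays in cyclic fashion cuts its complement into three sectors, each tiled by
rhombi of a single type. For one of the two cyclic directions this tiling
contains the row $Z\setminus T$. So the complement of $Z$ can be tiled.

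By~\eqref{eq:Jacobi}, replacing $T$ by $Z$ multiplies $\Omega(\cT)$ by
$\bigl|\det\cG|_{Z\setminus T}\bigr|$. By Proposition~\ref{prop:Shape}, this
factor has a positive limit as $d\to\infty$. By Theorem~\ref{thm:Expand}, its
logarithm is a constant, plus a real-linear function of $A_j$, plus
$O(d^{-2+\epsilon})$. The same is true when $T+v$ is replaced by $Z$ in $\cT'$,
and a step of any hole changes $A_j$ by only $O(d^{-2})$. Subtracting,
\begin{equation}\label{eq:Step}
\log\Omega(\cT')-\log\Omega(\cT)=\ell(q_j,v)+\Re\bigl(\tau(q_j,v)A_j\bigr)+O(d^{-2+\epsilon}),
\end{equation}
where $\ell\in\mathbb R$ and $\tau\in\mathbb C$ depend only on the arguments
shown.

These coefficients are fixed by translation invariance. Take non-zero charges
$q_1,\dots,q_n$ with sum zero, distinct points $y_j\in\mathbb C$, and centres
$z_j=Ry_j+O(1)$. Moving every hole by $v$, one at a time, leaves $\Omega$
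unchanged. Letting $R\to\infty$ in the sum of the equations~\eqref{eq:Step} gives
\[
\sum_j\ell(q_j,v)=0,\qquad
\Re\sum_{i<j}\frac{\tau(q_j,v)q_i-\tau(q_i,v)q_j}{y_j-y_i}=0.
\]
Letting $y_i$ approach $y_j$ from an arbitrary direction shows that each
numerator vanishes. Since the charges are arbitrary, $\ell(q,v)=q\ell(v)$ and
$\tau(q,v)=q\tau(v)$ for some $\ell(v)$ and $\tau(v)$.

Finally take charges $2$ and $-2$, with $z_1-z_2=Ry+O(1)$ and $|y|>|v|$, and move
the first hole $R$ times by $v$. Comparing~\eqref{eq:Step} with~\eqref{eq:Two}
gives
\[
-2\log\Bigl|1+\frac vy\Bigr|=2R\,\ell(v)
-2\Re\Bigl(\frac{\tau(v)}v\log\Bigl(1+\frac vy\Bigr)\Bigr)+o(1).
\]
This holds for every such $y$, so $\ell(v)=0$ and $\tau(v)=v$.
\end{proof}

\begin{prop}\label{prop:Tri}
For charges $\mathbf q=(q_1,\dots,q_n)$ with sum zero there is a constant
$c(\mathbf q)>0$ such that
\[
\Omega(\cT)=c(\mathbf q)\bigl(1+O(d^{-1+\epsilon})\bigr)\prod_{i<j}|z_i-z_j|^{q_iq_j/2}.
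\]
Moreover $c(\mathbf q)=\prod_jc(q_j,-q_j)^{1/2}$.
\end{prop}

\begin{proof}
Put $\Lambda(\cT)=\log\Omega(\cT)-\frac12\sum_{i<j}q_iq_j\log|z_i-z_j|$. By
Proposition~\ref{prop:Step}, one step of one hole changes $\Lambda$ by
$O(d^{-2+\epsilon})$. A motion of the centres at bounded speed can be followed,
to within a bounded distance, by boundedly many steps per unit time.

Given $\cT$, choose a unit vector $u$ such that the projection of each $z_i-z_j$
onto $u$ has length at least $cd$. This is possible with $c=c(n)>0$, since each
pair excludes a set of directions of measure $O(c)$. Move the centre with the
$r$-th smallest projection at velocity $ru$. At time $t$ all distances are at
least $cd+t$, so the total change in $\Lambda$ is at most
\[
O\Bigl(\sum_{t\ge0}(cd+t)^{-2+\epsilon}\Bigr)=O(d^{-1+\epsilon}).
\]
As $t\to\infty$ the centres are $ty_j+O(1)$, for distinct points $y_j$. Do the
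same for a second system $\cT'$, with least distance $d'$, to obtain points
$y'_j$. Join $(y_j)$ to $(y'_j)$ by a fixed smooth path of tuples of distinct
points. Following this path scaled by $t$ takes $O(t)$ steps, with all distances
at least of order $t$, and so changes $\Lambda$ by $O(t^{-1+\epsilon})$. Letting
$t\to\infty$ gives
\[
\Lambda(\cT)-\Lambda(\cT')=O(d^{-1+\epsilon}+d'^{\,-1+\epsilon}),
\]
which proves the first assertion.

Now fix two neutral systems, with charges $\mathbf q$ and $\mathbf q'$, and send
one of them to infinity. The matrix $V$ of their union is the sum of their
matrices, and $K^{-1}$ decays. So by Theorem~\ref{thm:Exact} the correlation of
the union tends to the product of the correlations. By neutrality, the Coulomb
factors between the two systems have product tending to $1$. Letting the
distances within each system grow then shows that
$c(\mathbf q,\mathbf q')=c(\mathbf q)c(\mathbf q')$. Also $c$ is a symmetric
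function of the charges, and a half-turn shows that
$c(-\mathbf q)=c(\mathbf q)$. Hence
$c(\mathbf q)^2=c(\mathbf q,-\mathbf q)=\prod_jc(q_j,-q_j)$.
\end{proof}

To find $c(k,-k)$ it is now enough to examine one direction. This requires the
following case of Ehrhardt's theorem~\cite{Ehr}, as stated
in~\cite[Theorem 1.1]{DIK}. Let $s_1\ne s_2$ lie on the unit circle, and let
$\beta\in\mathbb R\setminus\mathbb Z$. The $L\times L$ Toeplitz determinant with
symbol $\prod_{j=1}^2e^{i\beta(\arg(s/s_j)-\pi)}$, where $0<\arg<2\pi$, has
modulus asymptotic to
\begin{equation}\label{eq:FH}
(|s_1-s_2|/L)^{2\beta^2}\,G(1+\beta)^2G(1-\beta)^2.
\end{equation}

\begin{prop}\label{prop:Const}
For $k\ge0$ one has $c(k,-k)=(2\pi)^{-k}G(1+k/2)^4$.
\end{prop}

\begin{proof}
The case $k=0$ is trivial. For $k\ge1$ let $\cH_L$ consist of
$w_0,\dots,w_{k-1}$ and $b_L,\dots,b_{L+k-1}$. Each of these two rows forces
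$k(k-1)/2$ rhombi of type $1$, with which it makes up a triangle of side $k$. The
centres of the two triangles are $a_1L+O(1)$ apart. It therefore suffices to show
that
\begin{equation}\label{eq:Goal}
\Omega(\cH_L)\sim(2\pi a_1)^{-k}\,G(1+k/2)^4\,(a_1/L)^{k^2/2}.
\end{equation}
The signs $\sigma=(-1)^k$ on the edges $\{w_x,b_x\}$ with $k\le x<L$, and
$\sigma=1$ elsewhere, are admissible. Performing the $t_1$-integration in the
definition of $K^{-1}$ gives
\[
a_1K^{-1}(b_x,w_y)=\frac1{2\pi}\int_Is^{x-y}\,|ds|,
\]
where $I$ is the arc~\eqref{eq:Arc}. Its end points satisfy
$|\zeta-\bar\zeta|=a_1$.

Let $k$ be odd. Add to $K$ the entries $-2a_1$ at $(w_x,b_x)$ for $k\le x<L$, and
an indeterminate at $(w_x,b_{L+x})$ for $0\le x<k$. The coefficient of the $k$-th
power of the indeterminate in the determinant is, up to sign, the minor that
counts tilings with $\cH_L$ removed. Dividing by the unperturbed determinant and
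passing to the limit, as in Theorem~\ref{thm:Exact}, gives
\[
\Omega(\cH_L)=(2a_1)^{-k}\Bigl|\det\bigl(\delta_{xy}-2a_1K^{-1}(b_x,w_y)
\bigr)_{k\le x<L+k,\ 0\le y<L}\Bigr|.
\]
This is a Toeplitz determinant with symbol $s^{-k}(1-2\cdot\one_I)$. Up to a
constant of modulus one, that is the symbol in Ehrhardt's theorem with
$\beta=-k/2$ and $\{s_1,s_2\}=\{\zeta,\bar\zeta\}$. From $G(z+1)=\Gamma(z)G(z)$
and the reflection formula for $\Gamma$, induction on odd $k$ gives
$G(1-k/2)^2=\pi^{-k}G(1+k/2)^2$. So~\eqref{eq:FH} yields~\eqref{eq:Goal}.

Let $k=2l$ be even. Then $a_1^k\Omega(\cH_L)$ is the modulus of the determinant
of the form $\frac1{2\pi}\int_Is^Lp(s)\overline{p'(s)}\,|ds|$ on polynomials of
degree less than $k$, in the monomial basis. Change to the basis
\[
(s-\bar\zeta)^l(s-\zeta)^r,\qquad(s-\zeta)^l(s-\bar\zeta)^r\qquad(0\le r<l).
\]
The determinant of this change of basis is a resultant, of modulus $a_1^{l^2}$.
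Now integrate by parts. In each of the two diagonal blocks, the $(r,r')$-entry is
asymptotic to $(2\pi)^{-1}a_1^{2l}(r+r')!\,L^{-r-r'-1}$, up to unimodular row and
column factors. In the other two blocks it is $o(L^{-r-r'-1})$. Since
$\det((r+r')!)_{0\le r,r'<l}=\prod_{r<l}r!^2=G(1+l)^2$, it follows that
\[
a_1^{2l^2}\cdot a_1^k\,\Omega(\cH_L)\sim
\bigl((2\pi)^{-l}a_1^{2l^2}L^{-l^2}G(1+l)^2\bigr)^2,
\]
which is~\eqref{eq:Goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Slope}]
For any hole $h$ put
\[
C(h)=\kappa(h)\,(2\pi)^{-|q(h)|/2}\,G(1+|q(h)|/2)^2.
\]
By Propositions~\ref{prop:Shape}, \ref{prop:Tri} and~\ref{prop:Const}, for holes
of total charge zero,
\begin{equation}\label{eq:Neutral}
\Omega(h_1\cup\dots\cup h_n)=\Bigl(\prod_jC(h_j)+O(d^{-1+\epsilon})\Bigr)
\prod_{i<j}d_\theta(h_i,h_j)^{\frac12q(h_i)q(h_j)}.
\end{equation}
Here the centres of the attached triangles have been replaced by the marked
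points, at the cost of a factor $1+O(1/d)$. Applied to $h$ and a distant
translate of $T_{-q(h)}$, equation~\eqref{eq:Neutral} shows that $C(h)$ does not
depend on where the triangle was attached, and that $C(h)=\Omega(h)$ when $h$ is
neutral. So $\Omega$ may be extended to all holes by putting $\Omega=C$.

Part (i) is Theorem~\ref{thm:Exact}, and part (iii) is contained in
Proposition~\ref{prop:Shape}. Part (iv) holds because $\kappa=1$ for a triangle
attached to itself. For part (ii), let $\cH=\bigcup h_j$ have charge $s$, and add
a translate of $T_{-s}$ at distance $R$. Apply~\eqref{eq:Neutral} twice: once to
the $n+1$ holes, and once with $\cH$ regarded as a single hole. Multiply both
expressions by $R^{s^2/2}/\Omega(T_{-s})$ and let $R\to\infty$. The first error
term is uniform in $R$, and the second tends to zero, so (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
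Take all $\theta_i=\pi/3$, so that $a_i=\sqrt3$ and
$d_\theta(h_i,h_j)=\sqrt3\,d(h_i,h_j)$. Let $|h|$ be the number of unit triangles
in $h$, and put
\[
\omega'(h)=3^{|h|/4-q(h)^2/8}\,\Omega(h).
\]
If $h$ is neutral then $a^{\bm(h)}=3^{|h|/4}$. So by Theorem~\ref{thm:Exact}, the
limit~\eqref{eq:Corr} equals $\omega'(h)$, both for hexagons and for tori. Since
$2\sum_{i<j}q_iq_j=(\sum_jq_j)^2-\sum_jq_j^2$, Theorem~\ref{thm:Slope} translates
into the three assertions of Theorem~\ref{thm:Main}, with $\omega'$ in place of
$\omega$; for the last of them, note that a triangle of side $k$ has $|h|=k^2$.
In particular $c_0=\omega'(T_1)^2$, and
\[
R^{|q(\cH)|/2}\,\omega'(\cH\cup t_R)\to\omega'(\cH)\,\omega'(T_1).
\]
By induction on $|q(\cH)|$, the limits~\eqref{eq:Charged} exist and
$\omega=\omega'$.
\end{proof}

\end{document}
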